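\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathscr D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\oB}{\overline B}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{\bf\Large The Sharp Range of Endpoint Lorentz Inequalities
for Riesz Potentials under Differential Constraints}
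\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\ge2$, $\alpha\in(0,n)$, $q\in[1,\infty)$, and $\gamma=n-q(n-\alpha)$.
Let $L(D)$ be a homogeneous differential operator with constant coefficients,
and let $\kappa$ be the least dimension of a flat measure annihilated by $L(D)$.
We prove that
\[
\|I_\alpha F\|_{L^{q,1}(\mu)}\le C\int_{\R^n}(M_\gamma\mu)^{\frac1q}\,d|F|
\]
for every locally finite measure $\mu$ and every vector measure $F$ with $L(D)F=0$,
provided that $q>1$ and $\kappa\ge1$, or $q=1$ and $\alpha>n-\kappa$.
Here $M_\gamma$ is the fractional maximal operator. We also show that this range is sharp.
The case $L(D)=\operatorname{curl}$, $q=\frac n{n-\alpha}$ is due to Hu, Yang, and Yuan.
The main new tool is an $L^2$ estimate for nonnegative functions whose spectrum lies
near a real algebraic cone. It also shows that $F$ charges no set of Hausdorff dimension
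less than $\kappa$, which is the dimension bound conjectured by Rai\c t\u a and by
Arroyo-Rabasa, De Philippis, Hirsch, and Rindler.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $n\ge2$. In this article, $\mu$ is always a locally finite nonnegative Borel
measure on $\R^n$, and $F$ is an $\R^N$-valued Radon measure with locally finite
total variation $|F|$. For $\alpha\in(0,n)$ and $\gamma<n$, the \emph{Riesz potential}
and the \emph{fractional maximal function} are
\[
I_\alpha F(x):=c_{n,\alpha}\int_{\R^n}\frac{dF(y)}{|x-y|^{n-\alpha}}
\quad\text{and}\quad
M_\gamma\mu(x):=\sup_{r>0}r^\gamma\frac{\mu(B(x,r))}{|B(x,r)|},
\]
where $c_{n,\alpha}$ is the usual normalization. Definition~\ref{def:kernel} explains how
the first integral is read when it does not converge absolutely.

The operator $I_\alpha$ does not map $L^1$ into $L^{n/(n-\alpha)}$, but it does so on
suitable spaces of vector fields. Consider an operator of order $l\ge1$ and its symbol,
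\[
L(D):=\sum_{|\beta|=l}L_\beta\partial^\beta,\qquad
L(\xi):=\sum_{|\beta|=l}L_\beta\xi^\beta,
\]
where the $L_\beta$ are real matrices with $N$ columns. We call $F$ \emph{$L$-free} in an
open set if $L(D)F=0$ there in the sense of distributions.
Van Schaftingen \cite{VS} showed that $I_\alpha$ maps $L$-free fields in $L^1$ into
$L^{n/(n-\alpha)}$ when $L(D)$ is \emph{cocanceling}, that is, when
$\bigcap_\xi\ker L(\xi)=\{0\}$. The target was improved to $L^{n/(n-\alpha),1}$ by
Spector \cite{Sp20} for the curl, by Hernandez and Spector \cite{HS} for the divergence,
and by Stolyarov \cite{St22} for all cocanceling operators.

For general measures, Bortz et al.\ \cite{BMOPR} proved that, for any $u\in C_{\rm c}^\infty(\R^n)$,
\begin{align}\label{eq:BMOPR}
\|u\|_{L^{q,1}(\mu)}\le C\int_{\R^n}|\nabla u|\,(M_{n-q(n-1)}\mu)^{\frac1q}\,dx,
\qquad 1\le q\le\frac n{n-1}.
\end{align}
Answering a question from that paper, Hu, Yang, and Yuan \cite[Theorem 1.1]{HYY} obtained
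\begin{align}\label{eq:HYY}
\|I_\alpha f\|_{L^{\frac n{n-\alpha},1}(\mu)}
\le C\int_{\R^n}|Rf|\,(M_0\mu)^{1-\frac\alpha n}\,dx
\end{align}
for any $\alpha\in(0,n)$ and $f\in C_{\rm c}^\infty(\R^n)$, where $Rf:=\nabla I_1f$.
They also proved the corresponding estimate for curl-free fields.
Both \eqref{eq:BMOPR} and \eqref{eq:HYY} rest on the coarea formula, which is specific to gradients.

The case $q=1$ is the most delicate one. When $M_\alpha\mu$ is bounded, it is the trace inequality
\begin{align}\label{eq:trace}
\int_{\R^n}|I_\alpha F|\,d\mu\le C\|M_\alpha\mu\|_{L^\infty}|F|(\R^n).
\end{align}
This is known for gradients when $\alpha>1$ and for divergence-free fields when
$\alpha>n-1$; see \cite{RSS,SSS}. A martingale model is treated in \cite{StTrace}.
Spector and Stolyarov \cite{SS} describe the validity of \eqref{eq:trace} under general
constraints as open, together with the related problem of finding the least Hausdorff
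dimension of an $L$-free measure.

We show that these questions are all decided by the integer
\begin{align}\label{eq:kappa}
\kappa:=\min\left\{\dim\Pi:\ \text{there is }e\in\R^N\setminus\{0\}
\text{ with }L(\xi)e=0\text{ for all }\xi\in\Pi^\perp\right\},
\end{align}
where $\Pi$ runs over the linear subspaces of $\R^n$. This number is denoted by $\ell^*$ in \cite{ADHR}.
The condition in \eqref{eq:kappa} says that the flat measure $e\,\cH^{\dim\Pi}|_\Pi$ is $L$-free.
In particular, $\kappa\ge1$ if and only if $L(D)$ is cocanceling. One has $\kappa=n-1$ for
the curl, $\kappa=1$ for the divergence, and $\kappa=n-k$ for the exterior derivative on $k$-forms.
We say that $L(D)$ has \emph{constant rank} if the rank of $L(\xi)$ is the same for all $\xi\ne0$.

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,n)$, $q\in[1,\infty)$, and $\gamma:=n-q(n-\alpha)$. Consider the condition
\begin{align}\label{eq:range}
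q>1\ \text{and}\ \kappa\ge1,\qquad\text{or}\qquad q=1\ \text{and}\ \alpha>n-\kappa.
\end{align}
\begin{enumerate}[{\rm(i)}]
\item If \eqref{eq:range} holds, then there is a constant $C$, depending only on $L$,
$\alpha$, and $q$, such that, for any $\mu$ and any $F$ that is $L$-free in $\R^n$,
\begin{align}\label{eq:main}
\|I_\alpha F\|_{L^{q,1}(\mu)}\le C\int_{\R^n}(M_\gamma\mu)^{\frac1q}\,d|F|.
\end{align}
One may replace $I_\alpha F$ by $K*F$ for any kernel $K$ of order $\alpha$
(see Definition~\ref{def:kernel}). If $\mu$ is concentrated on a ball $B$, it is enough that
$F$ be $L$-free in $2B$.
\item If \eqref{eq:range} fails, then there are a measure $\mu$ concentrated on $B(0,1)$ and a
measure $F$, $L$-free in $B(0,2)$, for which the right-hand side of \eqref{eq:main} is
finite and the left-hand side is infinite. If $(q,\alpha)\ne(1,n-\kappa)$, or if $L(D)$ has
constant rank, then $F$ can be taken $L$-free in $\R^n$.
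\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[{\rm(i)}]
\item Condition \eqref{eq:range} is thus necessary and sufficient for the local form of
\eqref{eq:main} for every $L(D)$, and for the global form whenever $L(D)$ has constant rank.
Without a rank condition, the global form can hold at $(q,\alpha)=(1,n-\kappa)$ for a trivial
reason: if $L(D)=\partial_1$, its right-hand side is infinite unless $\mu=0$ or $F=0$.
\item Taking $L(D)=\operatorname{curl}$ and $q=\frac n{n-\alpha}$ gives the curl-free estimate
of \cite{HYY}. Taking $\mu=dx$ and the same $q$ gives the Lorentz estimate of \cite{St22} for
differential constraints, which our proof does not use.
\item Taking $q=1$ gives \eqref{eq:trace} for all $\alpha>n-\kappa$, with the pointwise weight
$M_\alpha\mu$ in place of its supremum.
\end{enumerate}
\end{remark}

In the setting of \eqref{eq:HYY}, the theorem reads as follows.

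\begin{corollary}\label{cor:R}
Let $\alpha$, $q$, and $\gamma$ be as in Theorem~\ref{thm:main}, and assume that $q>1$ or $\alpha>1$.
Then, for any $\mu$ and any $f\in C_{\rm c}^\infty(\R^n)$,
\[
\|I_\alpha f\|_{L^{q,1}(\mu)}\le C_{n,\alpha,q}\int_{\R^n}|Rf|\,(M_\gamma\mu)^{\frac1q}\,dx.
\]
\end{corollary}

\begin{remark}
The choice $q=\frac n{n-\alpha}$ is \eqref{eq:HYY}. The excluded cases were already settled:
for $q=1$, the inequality is true when $\alpha=1$ \cite{BMOPR} and false when $\alpha<1$ \cite{Sp19}.
The first of these shows that a kernel with extra cancellation can remain bounded at
$(q,\alpha)=(1,n-\kappa)$. We do not classify such kernels.
\end{remark}

We also obtain \eqref{eq:BMOPR} with the gradient replaced by an elliptic operator.

\begin{corollary}\label{cor:A}
Let $\mathbb A(D)$ be a homogeneous operator of order $k$ with constant real coefficients, whose
symbol $\mathbb A(\xi)$ is injective for $\xi\ne0$. Let $\kappa$ be the least dimension of a proper subspace
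$\Pi$ such that $\bigcap_{\xi\in\Pi^\perp\setminus\{0\}}\operatorname{im}\mathbb A(\xi)\ne\{0\}$.
Let $\alpha\in\{1,\dots,\min\{k,n-1\}\}$ and $q$ satisfy \eqref{eq:range}, and let
$\gamma:=n-q(n-\alpha)$. Then, for any $\mu$ and any smooth compactly supported $u$,
\[
\|\nabla^{k-\alpha}u\|_{L^{q,1}(\mu)}
\le C_{\mathbb A,\alpha,q}\int_{\R^n}|\mathbb A(D)u|\,(M_\gamma\mu)^{\frac1q}\,dx.
\]
\end{corollary}

\begin{remark}
For $\alpha=1$ and $q>1$, the version with $L^q(\mu)$ on the left and the supremum of
$M_\gamma\mu$ on the right is due to Gmeineder, Rai\c t\u a, and Van Schaftingen \cite{GRV}.
\end{remark}

The estimate behind the threshold $n-\kappa$ also solves the dimension problem.
Here lower-order terms are allowed.

\begin{theorem}\label{thm:dim}
Let $\mathcal A:=L(D)+\sum_{|\beta|<l}L_\beta\partial^\beta$ have constant coefficients, and let $F$ be an
$\R^N$-valued Radon measure on an open set $U\subset\R^n$ with $\mathcal AF=0$.
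Then $|F|(E)=0$ for any Borel set $E\subset U$ of Hausdorff dimension less than $\kappa$.
\end{theorem}

\begin{remark}
Flat measures show that $\kappa$ is optimal when $\mathcal A=L(D)$. This bound is
\cite[Conjecture 1.6]{ADHR}, where it is also credited to Rai\c t\u a. It was known for
first-order operators and for scalar second-order operators \cite{AR,ADHR}; see
\cite{Ay,StDim} for further partial results. For example,
$\partial_1^3+\partial_2^3+\partial_3^3$ on $\R^3$ has $\kappa=2$, while \cite{ADHR} gives the lower bound $1$.
The stronger endpoint assertion $|F|\ll\cH^\kappa$, which is also suggested in \cite{ADHR}, is not proved here.
\end{remark}

The proof of Theorem~\ref{thm:main} has two parts. The first, Proposition~\ref{pro:pos},
concerns solutions $e\nu$ with $e$ a fixed vector and $\nu\ge0$. The spectrum of $\nu$ lies
essentially in the cone $\{\xi:L(\xi)e=0\}$. Restricting $\widehat\nu$ to a hyperplane
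amounts to projecting $\nu$, which preserves positivity, so we can argue by induction on $n$.
An induction on scales transfers the resulting bound from hyperplanes to nearly flat Lipschitz
graphs, and countably many such graphs cover the cone. Projections were already used for the
dimension problem in \cite{ADHR}. The passage from flat to nearly flat objects is in the spirit
of \cite{Gu,HoSh}.

The second part, Proposition~\ref{pro:dyadic}, shows that at each scale a general $F$ either is close
to such a solution or loses mass under averaging, and that these losses telescope.
This dichotomy comes from the martingale model of Ayoush, Stolyarov, and Wojciechowski \cite{ASW}.
Stolyarov \cite{St22} carried it to $\R^n$ by means of the heat flow and a compactness argument.
We use compactly supported kernels instead. This localizes the estimates to arbitrary open sets,
so that the weight can be treated through its level sets, as in \cite{HYY}.

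Section~\ref{sec:pre} contains definitions and a localization lemma.
Propositions~\ref{pro:pos} and \ref{pro:dyadic} are proved in Sections~\ref{sec:pos} and
\ref{sec:dyadic}, respectively, and the results above are deduced in Section~\ref{sec:proofs}.

Finally, we fix some notation. Balls $B(x,r)$ are open, $B_r:=B(0,r)$, and $2B$ is the concentric
double of $B$. We write $\|\cdot\|_p$ for the norm of $L^p(dx)$, $p'$ for the conjugate exponent,
$\cH^s$ for Hausdorff measure, and $\widehat u(\xi):=\int u(x)e^{-2\pi ix\cdot\xi}\,dx$.
The symbol $\lesssim$ hides a constant that depends only on the fixed parameters of the statement
being proved.

\section{Preliminaries}\label{sec:pre}

For $q\in[1,\infty)$, the \emph{Lorentz space} $L^{q,1}(\mu)$ is defined by
\[
\|f\|_{L^{q,1}(\mu)}:=q\int_0^\infty\mu(\{|f|>\lambda\})^{\frac1q}\,d\lambda.
\]
This expression is a norm and obeys the monotone convergence theorem.
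Moreover, $L^{q,1}(\mu)\subset L^q(\mu)$, with equality when $q=1$.

Fix a nonnegative radial $\psi\in C_{\rm c}^\infty(\R^n)$, supported in $\{\frac14\le|x|\le1\}$,
such that $\sum_{j\in\Z}\psi(2^jx)=1$ for $x\ne0$.

\begin{definition}\label{def:kernel}
A \emph{kernel of order $\alpha$} is a matrix-valued function $K\in C^1(\R^n\setminus\{0\})$ with
$|K(x)|+|x||\nabla K(x)|\le|x|^{\alpha-n}$. We put $K_j:=\psi(2^j\cdot)K$ and define
\[
K*F(x):=\sum_{j\in\Z}K_j*F(x)
\]
wherever the series converges absolutely. The Riesz kernel is a constant multiple of such a
kernel, and $I_\alpha F$ is understood in the same way.
\end{definition}

This agrees with the usual integral wherever the latter converges absolutely.
We shall prove that the series converges absolutely $\mu$-almost everywhere under the hypotheses of
Theorem~\ref{thm:main}(i), whenever the right-hand side of \eqref{eq:main} is finite.

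\begin{definition}
For a closed set $Z\subset\R^n$ and $\rho>0$, let $\cP(Z,\rho)$ be the set of all nonnegative
$u\in L^1(\R^n)$ with $\supp\widehat u\subset Z+\oB_\rho$.
For a closed cone $V$ and $\eta>0$, let
\[
V_\eta:=\{\xi:\dist(\xi,V)\le\eta|\xi|\}.
\]
\end{definition}

In each dimension $k$, fix a nonnegative even Schwartz function $\varphi_k$ on $\R^k$ with
$\|\varphi_k\|_2=1$, whose Fourier transform is positive on the open unit ball and zero elsewhere.
To construct it, let $\widehat{\varphi_k}$ be the convolution square of a smooth radial bump that is positive
exactly on $B_{1/2}$.

We shall often use the following observation. If $u\in\cP(Z,\rho)$, and $\phi$ is bounded,
nonnegative, and has spectrum in $\oB_r$, then $\phi u\in\cP(Z,\rho+r)$.

\begin{lemma}\label{lem:loc}
Let $u\in L^1(\R^n)$, let $\phi$ be a Schwartz function, and put $\phi_x:=\phi(\cdot-x)$.
If $X$ and $Y$ are Borel sets with $X+\supp\widehat\phi\subset Y$, then
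\[
\|\phi\|_2^2\int_X|\widehat u|^2\,d\xi\le\int_{\R^n}\int_Y|\widehat{\phi_xu}(\xi)|^2\,d\xi\,dx.
\]
\end{lemma}

\begin{proof}
Plancherel's theorem in the variable $x$ gives, for any $\xi$,
\[
\int_{\R^n}|\widehat{\phi_xu}(\xi)|^2\,dx
=\int_{\R^n}|\widehat\phi(\xi-\zeta)|^2|\widehat u(\zeta)|^2\,d\zeta.
\]
Integrate over $\xi\in Y$ and keep only the contribution of $\zeta\in X$.
\end{proof}

\section{$L^2$ Estimates for Nonnegative Solutions}\label{sec:pos}

The goal of this section is the following estimate.

\begin{proposition}\label{pro:pos}
Let $s\in(0,\kappa)$. There is a constant $C$, depending only on $L$ and $s$, with the following property.
If $e\in\R^N$ is a unit vector and $\nu$ is a finite nonnegative measure on $B_3$ such that $e\nu$ is
$L$-free in $B_3$, then, for any $\delta\in(0,1)$,
\[
\int_{B_1}\nu(B(x,\delta))^2\,dx\le C\delta^{n+s}\nu(B_3)^2.
\]
\end{proposition}

Subsection~\ref{sec:graph} passes from a hyperplane to nearby Lipschitz graphs.
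Subsection~\ref{sec:cone} uses this to estimate functions with spectrum near an algebraic cone.
Subsection~\ref{sec:pfpos} reduces Proposition~\ref{pro:pos} to that estimate.

\subsection{Restriction to Nearly Flat Graphs}\label{sec:graph}

Write $\xi=(\xi',\xi_n)$. For $g:\R^{n-1}\to\R$ and $\rho>0$, let
$\Sigma(g,\rho):=\{\xi:|\xi_n-g(\xi')|\le\rho\}$.

\begin{lemma}\label{lem:graph}
Let $0<\sigma<\tau$ and let $Z\subset\oB_3$ be compact. Assume that, for any $\rho>0$, $T\ge1$,
and $u\in\cP(Z,\rho)$,
\begin{align}\label{eq:H}
\int_{|\xi'|\le T\rho}|\widehat u(\xi',0)|^2\,d\xi'\le C_1T^\sigma\rho^{n-1}\|u\|_1^2.
\end{align}
Then there are $T\ge2$ and $C$, depending only on $n$, $\sigma$, $\tau$, and $C_1$, such that,
for any $\frac1T$-Lipschitz function $g$, any $\rho\in(0,1]$, and any $u\in\cP(Z,\rho)$,
\begin{align}\label{eq:graph}
\int_{\Sigma(g,\rho)}|\widehat u|^2\,d\xi\le C\rho^{-\tau}\int_{B_\rho}|\widehat u|^2\,d\xi.
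\end{align}
\end{lemma}

\begin{proof}
Let $T\ge2$, to be chosen below. Denote by $\Lambda(\rho)$ the least constant such that
\[
\int_{\R^{n-1}}|\widehat u(\xi',g(\xi'))|^2\,d\xi'\le\Lambda(\rho)\|u\|_1^2
\]
for all $u\in\cP(Z,\rho)$ and all $\frac1T$-Lipschitz $g$. Since $|\widehat u|\le\|u\|_1$, we have
$\Lambda(\rho)\le C_n(3+\rho)^{n-1}$. Applying the definition to the vertical translates of $g$ gives
\begin{align}\label{eq:slab}
\int_{\Sigma(g,t)}|\widehat u|^2\,d\xi\le2t\Lambda(\rho)\|u\|_1^2,
\qquad u\in\cP(Z,\rho),\ t>0.
\end{align}

\emph{Step 1: decomposition into tubes.}
Let $v\in\cP(Z,\rho)$. Put $\phi(x):=\phi'(x')\phi''(x_n)$, where
$\phi':=\varphi_{n-1}(T\rho\,\cdot)$ and $\phi'':=\varphi_1(\rho\,\cdot)$.
The spectrum of $\phi$ lies in $\{|\xi'|\le T\rho,\ |\xi_n|\le\rho\}$. Hence $\phi_xv\in\cP(Z,2T\rho)$, and
the Lipschitz bound on $g$ gives $\Sigma(g,\rho)+\supp\widehat\phi\subset\Sigma(g,3\rho)$.
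By positivity, $\|\phi_xv\|_1=\phi*v(x)$. Lemma~\ref{lem:loc} and \eqref{eq:slab} therefore yield
\[
\|\phi'\|_2^2\|\phi''\|_2^2\int_{\Sigma(g,\rho)}|\widehat v|^2\,d\xi
\le6\rho\Lambda(2T\rho)\|\phi*v\|_2^2.
\]
Let $\pi v(x'):=\int_\R v(x',x_n)\,dx_n$, so that $\widehat{\pi v}=\widehat v(\cdot,0)$.
We apply Young's inequality in the last variable, using $v\ge0$ and $\phi'\ge0$, and then
Plancherel's theorem and \eqref{eq:H}. This gives
\[
\|\phi*v\|_2^2\le\|\phi''\|_2^2\|\phi'*\pi v\|_2^2
\le\|\phi''\|_2^2\|\phi'\|_1^2\,C_1T^\sigma\rho^{n-1}\|v\|_1^2.
\]
Since $\|\phi'\|_1^2/\|\phi'\|_2^2=C_n(T\rho)^{1-n}$, we conclude that
\begin{align}\label{eq:tubes}
\frac1\rho\int_{\Sigma(g,\rho)}|\widehat v|^2\,d\xi
\le C_nC_1T^{\sigma-n+1}\Lambda(2T\rho)\|v\|_1^2.
\end{align}

\emph{Step 2: from the neighborhood to the graph.}
Let $u\in\cP(Z,\rho)$. For $t\in\R$, put $\chi_t(x):=\varphi_1(\rho x_n-t)$ and
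$v_t:=\chi_tu\in\cP(Z,2\rho)$. Then
\[
u=\int_\R\chi_tv_t\,dt\quad\text{and}\quad\int_\R\|v_t\|_1\,dt=\|\varphi_1\|_1\|u\|_1.
\]
Moreover,
\[
\widehat{\chi_tv_t}(\xi)=\int_{-1}^1\widehat{\varphi_1}(\lambda)e^{-2\pi i\lambda t}\,
\widehat{v_t}(\xi',\xi_n-\rho\lambda)\,d\lambda.
\]
The Cauchy--Schwarz inequality and \eqref{eq:tubes}, with $2\rho$ in place of $\rho$, give
\[
\int_{\R^{n-1}}|\widehat{\chi_tv_t}(\xi',g(\xi'))|^2\,d\xi'
\le\frac1\rho\int_{\Sigma(g,\rho)}|\widehat{v_t}|^2\,d\xi
\le C_nC_1T^{\sigma-n+1}\Lambda(4T\rho)\|v_t\|_1^2.
\]
Taking square roots and using Minkowski's integral inequality in $t$, we obtain
\[
\Lambda(\rho)\le C_2T^{\sigma-n+1}\Lambda(4T\rho),
\]
where $C_2$ depends only on $n$ and $C_1$.

\emph{Step 3: iteration.}
Since $\tau>\sigma$, we can fix $T$ so large that $C_2T^{\sigma-n+1}\le(4T)^{\tau-n+1}$.
Then $\rho^{\tau-n+1}\Lambda(\rho)$ does not decrease when $\rho$ is replaced by $4T\rho$.
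This function is bounded on $[2,8T]$, and hence
\begin{align}\label{eq:Lambda}
\Lambda(\rho)\lesssim\rho^{n-1-\tau},\qquad\rho\in(0,2].
\end{align}
Now let $\rho\in(0,1]$ and $u\in\cP(Z,\rho)$, and take $\phi:=\varphi_n(\rho\,\cdot)$.
Then $\phi_xu\in\cP(Z,2\rho)$ and $\Sigma(g,\rho)+\oB_\rho\subset\Sigma(g,3\rho)$.
By Lemma~\ref{lem:loc} and \eqref{eq:slab},
\[
\|\phi\|_2^2\int_{\Sigma(g,\rho)}|\widehat u|^2\,d\xi
\le6\rho\Lambda(2\rho)\|\phi*u\|_2^2
\le6\rho\Lambda(2\rho)\|\phi\|_1^2\int_{B_\rho}|\widehat u|^2\,d\xi.
\]
As $\|\phi\|_1^2/\|\phi\|_2^2=C_n\rho^{-n}$, the estimate \eqref{eq:graph} follows from \eqref{eq:Lambda}.
\end{proof}

\subsection{Spectrum near an Algebraic Cone}\label{sec:cone}

In the next lemma we also allow $n=1$.

\begin{lemma}\label{lem:cone}
Let $V\subset\R^n$ be the common zero set of finitely many real homogeneous polynomials of positive degree.
Assume that every linear subspace contained in $V$ has dimension at most $m$, and let $\theta>m$.
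Then there are $\eta\in(0,1)$ and $C$ such that, for any $u\in\cP(V_\eta,1)$ and $R\ge1$,
\[
\int_{B_R}|\widehat u|^2\,d\xi\le CR^\theta\|u\|_1^2.
\]
\end{lemma}

\begin{proof}
If $V=\R^n$, then $\theta>n$, and the claim follows from $|\widehat u|\le\|u\|_1$.
The same bound suffices if $V=\{0\}$, because then $V_{1/2}=\{0\}$. This covers $n=1$.
We now assume that $n\ge2$, that $V\ne\R^n$, and that the lemma holds in dimension $n-1$.
Fix $\sigma$ and $\tau$ with $m<\sigma<\tau<\theta$.

\emph{Step 1: hyperplanes.}
Let $H$ be a linear hyperplane, and choose orthonormal coordinates in which $H=\{\xi_n=0\}$.
Apply the induction hypothesis in $H$ to $V\cap H$ with exponent $\sigma$, and let
$\Gamma:=(V\cap H)_{\eta'}\subset H$ be the resulting cone. By compactness of the unit sphere,
there is $c\in(0,1]$ such that $\dist(\xi,V)\ge c|\xi|$ for all $\xi\in H\setminus\Gamma$.

Put $\eta_H:=c/2$. Every $\xi\in V_{\eta_H}+\oB_\rho$ satisfies $\dist(\xi,V)\le\eta_H|\xi|+2\rho$. Therefore
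\[
H\cap(V_{\eta_H}+\oB_\rho)\subset\Gamma\cup\oB_{4\rho/c}.
\]
Thus, if $u\in\cP(V_{\eta_H},\rho)$, its projection $\pi u$ belongs to $\cP(\Gamma,4\rho/c)$ on $H$,
and $\|\pi u\|_1=\|u\|_1$. After a dilation, the induction hypothesis gives \eqref{eq:H} for
$Z_H:=V_{\eta_H}\cap\oB_3$. Let $T_H$ and $C_H$ be the constants then provided by Lemma~\ref{lem:graph}.

\emph{Step 2: covering the cone.}
Let $p$ be a nonzero polynomial vanishing on $V$. It vanishes to finite order at each point, so
$V$ is contained in the union of the finitely many smooth hypersurfaces
\[
S_\beta:=\{\xi:\partial^\beta p(\xi)=0,\ \nabla\partial^\beta p(\xi)\ne0\}.
\]
Let $\xi_0\in S_\beta$, and let $H$ be the linear hyperplane parallel to the tangent plane at $\xi_0$.
A neighborhood of $\xi_0$ in $S_\beta$ is the graph of a $\frac1{T_H}$-Lipschitz function on a small ball of $H$.
This function extends to $H$ with the same Lipschitz constant. By the Lindel\"of property,
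$V$ is covered by countably many such graphs. Denote the corresponding hyperplanes and functions by $H_i$ and
$g_i$, $i\ge1$.

Let $\vartheta(\xi):=\widehat{\varphi_n}(\xi/2)/\widehat{\varphi_n}(0)$. Then $0\le\vartheta\le1$, and
$\vartheta\ge c_0$ on $\oB_1$ for some $c_0>0$. Since $\theta>\tau$, we can choose $\rho_i\in(0,1]$ such that
\begin{align}\label{eq:small}
\sum_iC_{H_i}\rho_i^{\theta-\tau}\le\frac{c_0^2}2.
\end{align}
Let $\Sigma_i:=\Sigma(g_i,\rho_i)$, taken in the coordinates attached to $H_i$. The interiors of these sets
cover the compact set $V\cap\oB_1$. Hence there are an integer $J$ and $\eta\in(0,1)$ such that
\begin{align}\label{eq:cover}
\{\xi\in\oB_1:\dist(\xi,V)\le3\eta\}\subset\Sigma_1\cup\dots\cup\Sigma_J.
\end{align}
We may also assume that $\eta\le\min\{\eta_{H_i},\rho_i\}$ for all $i\le J$.

\emph{Step 3: absorption.}
Let $u\in\cP(V_\eta,1)$, and define
\[
E(R):=\int_{B_R}|\widehat u|^2\,d\xi,\qquad E^*(R):=\sup_{1\le r\le R}r^{-\theta}E(r)<\infty.
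\]
For $R\ge1/\eta$, define $v$ by $\widehat v(\xi):=\vartheta(\xi)\widehat u(R\xi)$.
Then $v$ is nonnegative and integrable, and its spectrum lies in $(V_\eta\cap\oB_3)+\oB_\eta$.
In particular, $v\in\cP(Z_{H_i},\rho_i)$ for all $i\le J$. Also, $\oB_1\cap\supp\widehat v$ is contained in the
left-hand side of \eqref{eq:cover}. Lemma~\ref{lem:graph} gives
\[
c_0^2R^{-n}E(R)\le\sum_{i\le J}\int_{\Sigma_i}|\widehat v|^2\,d\xi
\le R^{-n}\sum_{i\le J}C_{H_i}\rho_i^{-\tau}E(\rho_iR).
\]
Since $1\le\rho_iR\le R$, this and \eqref{eq:small} imply that
$R^{-\theta}E(R)\le\frac12E^*(R)$ for all $R\ge1/\eta$. It follows that, for all $R\ge1$,
\[
E^*(R)\le\max\left\{E^*(1/\eta),\tfrac12E^*(R)\right\}.
\]
Therefore $E^*(R)\le E^*(1/\eta)\le|B_{1/\eta}|\,\|u\|_1^2$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:pos}}\label{sec:pfpos}

\begin{proof}[Proof of Proposition~\ref{pro:pos}]
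We may assume that $\nu(B_3)=1$. By compactness, it suffices to obtain a uniform constant for all $e$
near a fixed unit vector $e_0$. By \eqref{eq:kappa}, the subspaces contained in
$V:=\{\xi:L(\xi)e_0=0\}$ have dimension at most $n-\kappa$. Let $\eta$ be given by
Lemma~\ref{lem:cone} with $\theta:=n-s$, and let
\[
\Gamma:=\{\xi:\dist(\xi,V)\ge\eta|\xi|/2\}.
\]
For $e$ near $e_0$, the polynomial $p_e(\xi):=|L(\xi)e|^2$ satisfies $p_e(\xi)\gtrsim|\xi|^{2l}$ on $\Gamma$.
Moreover, $p_e(\partial)\nu=0$ in $B_3$.

For any $\chi\in C_{\rm c}^\infty(B_3)$, the Leibniz rule gives
\[
p_e(\partial)(\chi\nu)=\sum_{|\beta|<2l}\partial^\beta(\chi_\beta\nu),
\]
where each $\chi_\beta$ is a linear combination of derivatives of $\chi$ with coefficients bounded uniformly in $e$.
Thus $|\widehat{\chi\nu}(\xi)|\lesssim|\xi|^{-1}\sum_\beta|\widehat{\chi_\beta\nu}(\xi)|$ for
$\xi\in\Gamma\setminus B_1$. Iterating, we find that, for every $j\ge1$,
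\[
|\widehat{\chi\nu}(\xi)|\le C_{\chi,j}(1+|\xi|)^{-j},\qquad\xi\in\Gamma.
\]
Replacing $\chi$ by $x^\beta\chi$ gives the same decay for all derivatives of $\widehat{\chi\nu}$.

Now fix $\chi$ with $0\le\chi\le1$ and $\chi=1$ on $B_2$. Choose a smooth real even function $\Xi$, bounded together with
all its derivatives, that is supported in $\Gamma$ and equals $1$ outside $V_\eta\cup\oB_1$.
Define $G$ by $\widehat G:=\Xi\,\widehat{\chi\nu}$. Then $G$ is real and $|G(x)|\lesssim(1+|x|)^{-n-1}$.

The function $\Phi:=(1+|\cdot|)^{-n-1}*\varphi_n$ is integrable, has spectrum in $\oB_1$, and satisfies
$\Phi(x)\gtrsim(1+|x|)^{-n-1}$. Hence, for a large constant $C'$,
\[
\widetilde\nu:=\chi\nu+(C'\Phi-G)\,dx\ge\chi\nu.
\]
The measure $\widetilde\nu$ has bounded mass, and its spectrum lies in $V_\eta\cup\oB_1$.
Therefore $u:=\widetilde\nu*[\delta^{-n}\Phi(\cdot/\delta)]$ belongs to $\cP(V_\eta,1)$ and has spectrum in
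$\oB_{1/\delta}$. Lemma~\ref{lem:cone} gives $\|u\|_2^2\lesssim\delta^{s-n}$.
Since $u(x)\gtrsim\delta^{-n}\nu(B(x,\delta))$ for $x\in B_1$, the proposition follows.
\end{proof}

\section{Dyadic Estimates for Constrained Measures}\label{sec:dyadic}

In this section we attach two families of coefficients to $F$. One measures the size of $F$ at a given place
and scale, and the other measures cancellation.

Let $A\ge16$ be a power of $2$. Put $r_k:=A^{-k}$ and $h:=6\sqrt n$, and let
\[
\D_k:=\{r_k(z+[0,1)^n):z\in\Z^n\},\qquad k\in\Z.
\]
For $P\in\D_k$ with center $x_P$, let $\ch(P)$ be the set of cubes of $\D_{k+1}$ contained in $P$, and let
\[
P^+:=B(x_P,3hr_k),\qquad P^*:=B(x_P,10hr_k).
\]
Then $Q^*\subset P^*$ for $Q\in\ch(P)$. For each $k$, the balls $P^*$ with $P\in\D_k$ have overlap at most $N_0$,
where $N_0$ depends only on $n$.

For a bounded open set $\Omega$, let $\cG(\Omega)$ be the family of cubes $P$ with $P^*\subset\Omega$.
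Let $\cW(\Omega)$ consist of the cubes of $\cG(\Omega)$ whose parent is not in $\cG(\Omega)$.
The intersections of these families with $\D_k$ are denoted by $\cG_k(\Omega)$ and $\cW_k(\Omega)$.

Fix a smooth radial function $\omega$ of integral $1$ that is positive on $B_h$ and zero elsewhere.
Put $\omega_k:=r_k^{-n}\omega(\cdot/r_k)$. The infinite convolution
$\varpi_k:=\omega_k*\omega_{k+1}*\cdots$ converges weakly to a probability measure supported in $B_{2hr_k}$.
The functions $F_k:=\varpi_k*F$ are smooth and satisfy $F_k=\omega_k*F_{k+1}$. Hence
\[
\Delta_k:=\omega_k*|F_{k+1}|-|F_k|\ge0.
\]
For $P\in\D_k$, define
\[
a(P):=\int_P|F_k|\,dx,\qquad b(P):=\sum_{i\ge k}A^{k-i}\int_{P^+}\Delta_i\,dx.
\]

\begin{proposition}\label{pro:dyadic}
Let $\alpha\in(0,n)$, $p\in(1,2]$, and $s\in(0,\kappa)$. For every sufficiently large $A$, there is a
constant $C$ such that the following statements hold for any $F$.
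\begin{enumerate}[{\rm(i)}]
\item If $F$ is $L$-free in $P^*$, then
\[
\Bigg[\sum_{Q\in\ch(P)}a(Q)^p\Bigg]^{\frac1p}\le A^{-\frac s{p'}}a(P)+Cb(P).
\]
\item If $\Omega$ is a bounded open set and $v:\R^n\to[0,\infty]$ is lower semicontinuous, then
\[
\sum_{P\in\cG(\Omega)}b(P)\inf_{P^*}v+\sum_{P\in\cW(\Omega)}a(P)\inf_{P^*}v\le C\int_\Omega v\,d|F|.
\]
\item If $K$ is a kernel of order $\alpha$ and $r_{k+1}<2^{-j}\le r_k$, then
\[
|K_j*F|\le Cr_k^{\alpha-n}\sum_{P\in\D_k}[a(P)+b(P)]\mathbf 1_{P^*}.
\]
\end{enumerate}
\end{proposition}

Part (i) rests on the following stable form of Proposition~\ref{pro:pos}.

\begin{lemma}\label{lem:step}
Let $p\in(1,2]$, $s\in(0,\kappa)$, and $\Theta:=\omega_0*\omega_1$. For every sufficiently large $A$, there is a
constant $C_A$ such that, for any continuous $g:\R^n\to\R^N$ that is $L$-free in $B_{h/2}$,
\[
\|\omega_1*g\|_{L^p(B_{\sqrt n})}
\le A^{\frac{n-s}{p'}}\left|\int\Theta g\,dx\right|
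+C_A\left(\int\Theta|g|\,dx-\left|\int\Theta g\,dx\right|\right).
\]
\end{lemma}

\begin{proof}
We have $\Theta\ge c_n>0$ on $B_{h/2}=B_{3\sqrt n}$, with $c_n$ independent of $A$.
The left-hand side involves only the values of $g$ in $B_{2\sqrt n}$. It is therefore at most
$C'_A\int\Theta|g|\,dx$.

Suppose that no constant $C_A$ works for some $A$. Then there are admissible functions $g_i$ with
$\int\Theta|g_i|\,dx=1$ that violate the inequality with $C_A=i$. The left-hand sides are bounded, so
$|\int\Theta g_i\,dx|\to1$. Along a subsequence, $\int\Theta g_i\,dx$ tends to a unit vector $e$.
Since $|g_i-e|g_i||^2=2|g_i|(|g_i|-e\cdot g_i)$, the Cauchy--Schwarz inequality gives
\[
\int\Theta\,\big|g_i-e|g_i|\big|\,dx\le\left(2-2e\cdot\int\Theta g_i\,dx\right)^{\frac12}\to0.
\]
Along a further subsequence, $|g_i|\,dx$ converges weakly-$*$ in $B_{h/2}$ to a measure $\nu\ge0$ of mass at most
$1/c_n$. Then $g_i\,dx\to e\nu$, so $e\nu$ is $L$-free in $B_{h/2}$.
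Moreover, $\omega_1*g_i\to e\,\omega_1*\nu$ pointwise and boundedly on $B_{\sqrt n}$. Consequently,
\begin{align}\label{eq:contra}
\|\omega_1*\nu\|_{L^p(B_{\sqrt n})}\ge A^{\frac{n-s}{p'}}.
\end{align}

Fix $s_1\in(s,\kappa)$. We have $\omega_1*\nu(x)\lesssim A^n\nu(B(x,h/A))$. After a dilation by $\sqrt n$,
Proposition~\ref{pro:pos} gives $\|\omega_1*\nu\|_{L^2(B_{\sqrt n})}^2\lesssim A^{n-s_1}$.
Also $\|\omega_1*\nu\|_{L^1(B_{\sqrt n})}\lesssim1$. By H\"older's inequality,
\[
\|\omega_1*\nu\|_{L^p(B_{\sqrt n})}\lesssim A^{\frac{n-s_1}{p'}},
\]
with a constant independent of $A$. For large $A$, this contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:dyadic}]
(i) Let $P\in\D_k$ and $x\in P$. The function $g(y):=F_{k+2}(x+r_ky)$ is $L$-free in $B_{h/2}$.
It satisfies $\omega_1*g(y)=F_{k+1}(x+r_ky)$ and
\[
\int\Theta g\,dy=F_k(x),\qquad
\int\Theta|g|\,dy=|F_k(x)|+\Delta_k(x)+\omega_k*\Delta_{k+1}(x).
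\]
Since $P\subset B(x,\sqrt n\,r_k)$, Lemma~\ref{lem:step} gives
\[
r_k^{-\frac np}\|F_{k+1}\|_{L^p(P)}
\le A^{\frac{n-s}{p'}}|F_k(x)|+C_A[\Delta_k(x)+\omega_k*\Delta_{k+1}(x)].
\]
Integrating over $x\in P$, we get
\[
r_k^{\frac n{p'}}\|F_{k+1}\|_{L^p(P)}\le A^{\frac{n-s}{p'}}a(P)+AC_Ab(P).
\]
By H\"older's inequality on each $Q\in\ch(P)$, the left-hand side of (i) is at most
$r_{k+1}^{n/p'}\|F_{k+1}\|_{L^p(P)}$. This proves (i).

(ii) Let $\Omega^{(k)}:=\{x:\dist(x,\R^n\setminus\Omega)>2hr_k\}$ and $m_k:=\int_{\Omega^{(k)}}|F_k|\,dx$.
The support of $\varpi_k$ shows that $m_k\le|F|(\Omega)$. Since $\Omega^{(k)}+B_{hr_k}\subset\Omega^{(k+1)}$, we have
$\int_{\Omega^{(k)}}\Delta_k\,dx\le m_{k+1}-m_k$. Hence
\[
\sum_{k\in\Z}\int_{\Omega^{(k)}}\Delta_k\,dx\le|F|(\Omega).
\]
If $P\in\cG_k(\Omega)$, then $P^+\subset\Omega^{(i)}$ for all $i\ge k$. Therefore
\[
\sum_{P\in\cG(\Omega)}b(P)\le N_0\sum_{k\in\Z}\sum_{i\ge k}A^{k-i}\int_{\Omega^{(i)}}\Delta_i\,dx
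\le2N_0|F|(\Omega).
\]
Apply this to the open sets $\Omega\cap\{v>\lambda\}$ and integrate over $\lambda>0$. This bounds the first sum in (ii).

For the second sum, note that $a(P)\le|F|(P^+)$. If $P\in\cW_k(\Omega)$ and $y\in P^+$, then
\[
7hr_k\le\dist(y,\R^n\setminus\Omega)\le20hAr_k.
\]
Thus the balls $P^+$ with $P\in\cW(\Omega)$ lie in $\Omega$ and have bounded overlap. This proves (ii).

(iii) The function $K_j*F$ is continuous, so $K_j*F_i\to K_j*F$ pointwise as $i\to\infty$. Hence
\[
K_j*F=K_j*F_k+\sum_{i\ge k}(K_j-K_j*\omega_i)*F_{i+1}.
\]
All the kernels on the right are supported in $\oB_{(1+h)r_k}$. From
$|K_j|+r_k|\nabla K_j|\lesssim r_k^{\alpha-n}$ we get $|K_j-K_j*\omega_i|\lesssim A^{k-i}r_k^{\alpha-n}$.
Next, for any ball $B$,
\[
\int_B|F_{i+1}|\,dy\le\int_{B+B_{hr_i}}\omega_i*|F_{i+1}|\,dy=\int_{B+B_{hr_i}}(|F_i|+\Delta_i)\,dy.
\]
Iterating this down to level $k$ gives
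\[
\int_{B(x,(1+h)r_k)}|F_{i+1}|\,dy\le\int_{B(x,4hr_k)}(|F_k|+\Delta_k+\dots+\Delta_i)\,dy.
\]
Summing over $i$ with the factors $A^{k-i}$, we obtain
\[
|K_j*F(x)|\lesssim r_k^{\alpha-n}\int_{B(x,4hr_k)}\Bigg(|F_k|+\sum_{i\ge k}A^{k-i}\Delta_i\Bigg)\,dy.
\]
If $P\in\D_k$ meets $B(x,4hr_k)$, then $x\in P^*$. This proves (iii).
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Its Consequences}\label{sec:proofs}

We begin with the inequality itself, which follows from Proposition~\ref{pro:dyadic}.

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(i)}]
Let $d:=n-\alpha$, and let $K$ be a kernel of order $\alpha$. We prove the stronger estimate
\begin{align}\label{eq:besov}
\sum_{j\in\Z}\|K_j*F\|_{L^{q,1}(\mu)}\lesssim\int_{\R^n}w\,d|F|=:W,
\end{align}
where
\[
w(y):=(20h)^d\sup_{r>0}r^{-d}\mu(B(y,r))^{\frac1q}.
\]
The function $w$ is lower semicontinuous and is a constant multiple of $(M_\gamma\mu)^{1/q}$.
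We may assume that $W<\infty$, that $\mu$ is concentrated on a ball $B=B(x_0,\varrho)$, and that $F$ is $L$-free in $2B$.
The global statement then follows by restricting $\mu$ to larger and larger balls and using monotone convergence.

If $q>1$, we take $s:=\frac12$ and $p\in(1,\min\{q,2\})$, and require $A^{-s/p'}\le\frac12$.
If $q=1$, then $d<\kappa$. We take $s\in(d,\kappa)$ and $p:=2$, and require $N_0A^{d-s}\le\frac14$.
In either case, $A$ is also taken large enough for Proposition~\ref{pro:dyadic}.
Let $k_0$ be the least integer with $20hr_{k_0}\le\varrho$.

We first treat the scales $2^{-j}>r_{k_0}$. For such $j$, if $x\in B$ and $K_j(x-y)\ne0$, then
$\varrho+|y-x_0|\lesssim2^{-j}$. Since $|K_j|\lesssim2^{jd}$, summing a geometric series gives
\[
\sum_{2^{-j}>r_{k_0}}\|K_j*F\|_{L^{q,1}(\mu)}
\lesssim\int_{\R^n}\frac{\mu(B)^{1/q}}{(\varrho+|y-x_0|)^d}\,d|F|(y)\lesssim W.
\]

For the remaining scales, define, for $P\in\D_k$ and $\lambda>0$,
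\[
t(P):=r_k^{-d}\mu(P^*)^{\frac1q},\qquad\Omega_\lambda:=2B\cap\{w>\lambda\}.
\]
Then $t(P)\le\inf_{P^*}w$. If $k\ge k_0$ and $t(P)>0$, then $P^*$ meets $B$ and hence lies in $2B$. Thus
\begin{align}\label{eq:level}
P\in\D_k,\quad k\ge k_0,\quad t(P)>\lambda\quad\Longrightarrow\quad P\in\cG(\Omega_\lambda).
\end{align}
We now apply Proposition~\ref{pro:dyadic}(iii), noting that each $k$ corresponds to $\log_2A$ values of $j$.
Since $\|r_k^{-d}\mathbf 1_{P^*}\|_{L^{q,1}(\mu)}=q\,t(P)$, the terms containing $b(P)$ contribute at most a constant times
\[
\sum_{P\in\cG(2B)}b(P)t(P)\lesssim W,
\]
by Proposition~\ref{pro:dyadic}(ii). It remains to show that
\begin{align}\label{eq:goal}
\sum_{k\ge k_0}\Bigg\|r_k^{-d}\sum_{P\in\D_k}a(P)\mathbf 1_{P^*}\Bigg\|_{L^{q,1}(\mu)}\lesssim W.
\end{align}

\emph{Case 1: $q>1$.}
For an open set $\Omega\subset2B$, let $S_k(\Omega):=[\sum_{P\in\cG_k(\Omega)}a(P)^p]^{1/p}$.
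This is finite, and it vanishes for all sufficiently negative $k$. A cube of $\cG_{k+1}(\Omega)$ either belongs to
$\cW_{k+1}(\Omega)$ or has its parent in $\cG_k(\Omega)$. By Proposition~\ref{pro:dyadic}(i) and Minkowski's inequality,
\[
S_{k+1}(\Omega)\le\frac12S_k(\Omega)+C\sum_{P\in\cG_k(\Omega)}b(P)+\sum_{Q\in\cW_{k+1}(\Omega)}a(Q).
\]
Summing in $k$ and using Proposition~\ref{pro:dyadic}(ii) with $v=1$, we obtain
\begin{align}\label{eq:S}
\sum_{k\in\Z}S_k(\Omega)\lesssim|F|(\Omega).
\end{align}

For $k\ge k_0$ and $i\in\Z$, let $\mathcal E_{k,i}:=\{P\in\D_k:2^i<t(P)\le2^{i+1}\}$, and put
\[
f_{k,i}:=r_k^{-d}\sum_{P\in\mathcal E_{k,i}}a(P)\mathbf 1_{P^*},\qquad S:=S_k(\Omega_{2^i}).
\]
The set $\{f_{k,i}>N_0r_k^{-d}\lambda\}$ is covered by the balls $P^*$ with $P\in\mathcal E_{k,i}$ and $a(P)>\lambda$.
By \eqref{eq:level}, there are at most $(S/\lambda)^p$ such cubes, and there are none if $\lambda\ge S$.
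Each of them satisfies $\mu(P^*)\le(2^{i+1}r_k^d)^q$. Since $p<q$, it follows that
\[
\|f_{k,i}\|_{L^{q,1}(\mu)}\lesssim2^i\int_0^S\left(\frac S\lambda\right)^{\frac pq}d\lambda
\lesssim2^iS_k(\Omega_{2^i}).
\]
Cubes with $t(P)=0$ contribute nothing. By \eqref{eq:S}, the left-hand side of \eqref{eq:goal} is therefore at most a
constant times $\sum_{i\in\Z}2^i|F|(\Omega_{2^i})\lesssim W$.

\emph{Case 2: $q=1$.}
The bounded overlap of the balls $Q^*\subset P^*$ gives $\sum_{Q\in\ch(P)}t(Q)\le N_0A^dt(P)$.
By the Cauchy--Schwarz inequality, Proposition~\ref{pro:dyadic}(i), and the choice of $A$, we get, for any $P\in\cG(2B)$,
\begin{align*}
\sum_{Q\in\ch(P)}a(Q)t(Q)^{\frac12}
&\le\left[A^{-\frac s2}a(P)+Cb(P)\right]\left[N_0A^dt(P)\right]^{\frac12}\\
&\le\frac12a(P)t(P)^{\frac12}+C'b(P)t(P)^{\frac12}.
\end{align*}
We sum this over the generations of $\cG(\Omega)$ as in Case 1, and use Proposition~\ref{pro:dyadic}(ii) with
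$v=w^{1/2}$. For any open set $\Omega\subset2B$, this gives
\[
\sum_{P\in\cG(\Omega)}a(P)t(P)^{\frac12}
\lesssim\sum_{P\in\cG(\Omega)}b(P)t(P)^{\frac12}+\sum_{P\in\cW(\Omega)}a(P)t(P)^{\frac12}
\lesssim\int_\Omega w^{\frac12}\,d|F|.
\]
Using $t^{1/2}=\frac12\int_0^t\lambda^{-1/2}\,d\lambda$ and \eqref{eq:level}, we conclude that
\begin{align*}
\sum_{k\ge k_0}\sum_{P\in\D_k}a(P)t(P)
&\le\frac12\int_0^\infty\lambda^{-\frac12}\sum_{P\in\cG(\Omega_\lambda)}a(P)t(P)^{\frac12}\,d\lambda\\
&\lesssim\int_0^\infty\lambda^{-\frac12}\int_{\{w>\lambda\}}w^{\frac12}\,d|F|\,d\lambda=2W.
\end{align*}
This is \eqref{eq:goal} for $q=1$. Hence \eqref{eq:besov} holds in both cases, and part (i) follows.
\end{proof}

We next construct the counterexamples.

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(ii)}]
Let $\Pi$ and $e$ attain the minimum in \eqref{eq:kappa}. Put $d:=n-\alpha$, and write
$x=(y,z)\in\Pi\times\Pi^\perp$. The Fourier transform of $\cH^\kappa|_\Pi$ is $\cH^{n-\kappa}|_{\Pi^\perp}$, so
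$F^\Pi:=e\,\cH^\kappa|_\Pi$ is $L$-free in $\R^n$. If \eqref{eq:range} fails, one of the following cases occurs.

\emph{Case 1: $\kappa=0$.}
Take $F:=F^\Pi=e\delta_0$ and $d\mu:=|x|^{qd-n}\mathbf 1_{B_1}\,dx$.
Then $M_\gamma\mu(0)<\infty$, while $|I_\alpha F|=c|x|^{-d}$ does not belong to $L^q(\mu)$.

\emph{Case 2: $q=1$ and $1\le\kappa<d$.}
Take $F:=F^\Pi$ and $d\mu:=|z|^{-\alpha}\mathbf 1_{B_1}\,dx$. Since $\alpha<n-\kappa$, we have
$\mu(B(x,r))\lesssim\min\{r^d,1\}$. Hence $M_\alpha\mu(x)\lesssim(1+|x|)^{-d}$, which is $|F|$-integrable.
On the other hand, $|I_\alpha F(x)|=c|z|^{\kappa-d}$, so
\[
\int|I_\alpha F|\,d\mu=c\int_{B_1}|z|^{\kappa-n}\,dx=\infty.
\]

\emph{Case 3: $q=1$ and $\kappa=d$.}
Now $\dim\Pi^\perp=\alpha$. Let $\chi\in C_{\rm c}^\infty(\Pi)$ be nonnegative and equal to $1$ for $|y|\le2$. Put
\[
\nu:=\chi\,\cH^\kappa|_\Pi,\qquad d\mu:=|z|^{-\alpha}[\log(2/|z|)]^{-2}\mathbf 1_{B_1}\,dx.
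\]
Then $\mu(B(x,r))\lesssim r^\kappa$, so $M_\alpha\mu$ is bounded. Also $I_\alpha\nu(x)\gtrsim\log(2/|z|)$ on $B_1$, so
$\int I_\alpha\nu\,d\mu=\infty$. Thus $F:=e\nu$ is a counterexample that is $L$-free in $B_2$.

Suppose finally that, in Case 3, $L(D)$ has constant rank. Let $\mathbb P(\xi)$ be the orthogonal projection onto
$[\ker L(\xi)]^\perp$. Away from the origin it is smooth, even, and homogeneous of degree $0$, and
$\mathbb P(\xi)e=0$ on $\Pi^\perp$. Write $\xi=(\xi_\Pi,\xi_\perp)$, so that $\widehat\nu(\xi)=\widehat\chi(\xi_\Pi)$. Define
\[
\widehat{G_0}:=\Bigg[1-\sum_{j\ge1}\psi(2^{-j}\cdot)\Bigg]\widehat\nu\,e,\qquad
\widehat{G_j}:=\psi(2^{-j}\cdot)\,\widehat\nu\,\mathbb Pe\quad(j\ge1).
\]
The function $\psi\,\mathbb Pe$ is smooth, has compact support, and vanishes when $\xi_\Pi=0$. Hence the functions
$2^j\widehat{G_j}(\xi_\Pi,2^j\xi_\perp)$ form a bounded set in the Schwartz class. Consequently, for $j\ge0$,
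\[
|G_j(y,z)|\lesssim2^{-j}2^{j\alpha}(1+|y|)^{-n}(1+2^j|z|)^{-n}.
\]
This gives $\|G_j\|_1\lesssim2^{-j}$ and $\sup I_\alpha|G_j|\lesssim(1+j)2^{-j}$.
So $F:=e\nu-\sum_{j\ge0}G_j$ is a finite real measure, and $I_\alpha F-eI_\alpha\nu$ is bounded off $\Pi$.
By construction, $\widehat F(\xi)\in\ker L(\xi)$ for every $\xi$. Thus $F$ is a counterexample that is $L$-free in $\R^n$.
\end{proof}

Both corollaries use the following standard fact (see \cite[Section 2.4]{Gr}). If a multiplier is smooth away from the
origin and homogeneous of degree $-\alpha\in(-n,0)$, then its kernel is smooth away from the origin and homogeneous of degree
$\alpha-n$. It is therefore a constant multiple of a kernel of order $\alpha$.

\begin{proof}[Proof of Corollary~\ref{cor:R}]
The field $F:=Rf$ is smooth and curl-free, and $|F(x)|\le C_f(1+|x|)^{-n}$. We have
\[
\widehat{I_\alpha f}(\xi)=-i(2\pi|\xi|)^{-\alpha}\frac\xi{|\xi|}\cdot\widehat F(\xi).
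\]
Hence $I_\alpha f=K*F$ everywhere, with $K$ a constant multiple of a kernel of order $\alpha$.
For the curl, $\kappa=n-1\ge1$, so \eqref{eq:range} says exactly that $q>1$ or $\alpha>1$.
Theorem~\ref{thm:main}(i) now applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:A}]
Following \cite{VS}, consider the homogeneous polynomial symbol
\[
L:=\det(\mathbb A^*\mathbb A)\,\mathrm{Id}-\mathbb A\operatorname{adj}(\mathbb A^*\mathbb A)\mathbb A^*.
\]
For $\xi\ne0$, it satisfies $\ker L(\xi)=\operatorname{im}\mathbb A(\xi)$. So $F:=\mathbb A(D)u$ is $L$-free, and the two
definitions of $\kappa$ agree. Up to a constant factor, $\nabla^{k-\alpha}u$ is obtained from $F$ by the multiplier
$\xi^{\otimes(k-\alpha)}\otimes[(\mathbb A^*\mathbb A)^{-1}\mathbb A^*](\xi)$, which is homogeneous of degree $-\alpha$.
The claim follows from Theorem~\ref{thm:main}(i).
\end{proof}

It remains to deduce the dimension bound from Proposition~\ref{pro:pos}.

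\begin{proof}[Proof of Theorem~\ref{thm:dim}]
We may assume that $\kappa\ge1$. Let $\sigma:=|F|$, and fix $0<s<s_1<\kappa$.
For $\sigma$-almost every $x$, the point $x$ lies in $\supp\sigma$ and is a Lebesgue point of $dF/d\sigma$ with respect
to $\sigma$, with value a unit vector $e$. Fix such an $x$, and let $\rho_i\to0$.

Let $\sigma^{(i)}$ and $F^{(i)}$ be the images of $\sigma$ and $F$ under $y\mapsto(y-x)/\rho_i$, restricted to $B_3$ and divided
by $\sigma(B(x,3\rho_i))$. Along a subsequence, $\sigma^{(i)}\to\nu$ and $F^{(i)}\to e\nu$ weakly-$*$ in $B_3$, with
$\nu(B_3)\le1$. Since
\[
L(D)F^{(i)}=-\sum_{|\beta|<l}\rho_i^{\,l-|\beta|}L_\beta\partial^\beta F^{(i)},
\]
the limit $e\nu$ is $L$-free in $B_3$. For $\delta\in(0,\frac12)$ and $y\in B_1$, we have
$\limsup_i\sigma^{(i)}(B(y,\delta))\le\nu(B(y,2\delta))$. The reverse Fatou lemma and Proposition~\ref{pro:pos} give
\begin{align}\label{eq:blow}
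\limsup_{\rho\to0}\frac{1}{\rho^n\sigma(B(x,3\rho))^2}\int_{B(x,\rho)}\sigma(B(y,\delta\rho))^2\,dy
\le C\delta^{n+s_1},
\end{align}
where $C$ is independent of $x$ and $\delta$.

We use the cubes of Section~\ref{sec:dyadic}. Let $x\in P\in\D_k$, and put $\rho:=\sqrt n\,r_k$ and $\delta:=66/A$.
Then $P\subset B(x,\rho)$ and $B(x,3\rho)\subset P^*$. Moreover, $Q^*\subset B(y,\delta\rho)$ whenever $y\in Q\in\ch(P)$.
If $A$ is large enough, independently of $x$, then \eqref{eq:blow} shows that
\begin{align}\label{eq:decay}
\sum_{Q\in\ch(P)}\sigma(Q^*)^2
\le r_{k+1}^{-n}\int_P\sigma(B(y,\delta\rho))^2\,dy
\le C'A^{-s_1}\sigma(P^*)^2\le A^{-s}\sigma(P^*)^2
\end{align}
for all $k$ beyond a threshold depending on $x$.

Now let $E\subset U$ be a Borel set with $\sigma(E)>0$. There are a compact set $E'\subset E$ with $\sigma(E')>0$ and an
integer $k_1$ with the following property: whenever $k\ge k_1$ and $P\in\D_k$ meets $E'$, the closure of $P^*$ lies in $U$ and
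\eqref{eq:decay} holds. Iterating \eqref{eq:decay}, we find that, for $k\ge k_1$,
\[
(\sigma\otimes\sigma)\{(x,y)\in E'\times E':|x-y|\le r_k\}
\le\sum_{P\in\D_k,\ P\cap E'\ne\emptyset}\sigma(P^*)^2\le C_{E'}r_k^s.
\]
Hence $\iint_{E'\times E'}|x-y|^{-t}\,d\sigma(x)\,d\sigma(y)<\infty$ for every $t\in(0,s)$.
A set that carries a nonzero measure of finite $t$-energy has Hausdorff dimension at least $t$ (see \cite[Chapter 8]{Ma}).
So $E$ has dimension at least $s$. Letting $s\to\kappa$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR}
A.~Arroyo-Rabasa, An elementary approach to the dimension of measures satisfying a first-order linear PDE constraint,
Proc. Amer. Math. Soc. 148 (2020), 273--282.

\bibitem{ADHR}
A.~Arroyo-Rabasa, G.~De Philippis, J.~Hirsch and F.~Rindler, Dimensional estimates and rectifiability for measures
satisfying linear PDE constraints, Geom. Funct. Anal. 29 (2019), 639--658.

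\bibitem{Ay}
R.~Ayoush, On finite configurations in the spectra of singular measures, arXiv:2108.12036.

\bibitem{ASW}
R.~Ayoush, D.~Stolyarov and M.~Wojciechowski, Sobolev martingales, Rev. Mat. Iberoam. 37 (2021), 1225--1246.

\bibitem{BMOPR}
S.~Bortz, K.~Moen, A.~Olivo, C.~P\'erez and E.~Rela, Weighted Sobolev inequalities via the Meyers--Ziemer framework:
measures, isoperimetric inequalities, and endpoint estimates, arXiv:2603.05382.

\bibitem{GRV}
F.~Gmeineder, B.~Rai\c t\u a and J.~Van Schaftingen, On limiting trace inequalities for vectorial differential operators,
Indiana Univ. Math. J. 70 (2021), 2133--2176.

\bibitem{Gr}
L.~Grafakos, Classical Fourier Analysis, Third edition, Springer, New York, 2014.

\bibitem{Gu}
L.~Guth, A short proof of the multilinear Kakeya inequality, Math. Proc. Cambridge Philos. Soc. 158 (2015), 147--153.

\bibitem{HS}
F.~Hernandez and D.~Spector, Fractional integration and optimal estimates for elliptic systems,
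Calc. Var. Partial Differential Equations 63 (2024).

\bibitem{HoSh}
M.~Hochman and P.~Shmerkin, Local entropy averages and projections of fractal measures,
Ann. of Math. (2) 175 (2012), 1001--1059.

\bibitem{HYY}
P.~Hu, D.~Yang and W.~Yuan, Endpoint Lorentz inequality for Riesz potentials with respect to general measures,
arXiv:2610.23154.

\bibitem{Ma}
P.~Mattila, Geometry of Sets and Measures in Euclidean Spaces, Cambridge University Press, Cambridge, 1995.

\bibitem{RSS}
B.~Rai\c t\u a, D.~Spector and D.~Stolyarov, A trace inequality for solenoidal charges,
Potential Anal. 59 (2023), 2093--2104.

\bibitem{Sp19}
D.~Spector, A noninequality for the fractional gradient, Port. Math. 76 (2019), 153--168.

\bibitem{Sp20}
D.~Spector, An optimal Sobolev embedding for $L^1$, J. Funct. Anal. 279 (2020), Paper No. 108559.

\bibitem{SSS}
D.~Spector, C.~B.~Stockdale and D.~Stolyarov, An atomic decomposition for functions of bounded variation,
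arXiv:2505.02053.

\bibitem{SS}
D.~Spector and D.~Stolyarov, On dimension stable spaces of measures, arXiv:2405.10728.

\bibitem{St22}
D.~Stolyarov, Hardy--Littlewood--Sobolev inequality for $p=1$, Sb. Math. 213 (2022), 844--889.

\bibitem{StDim}
D.~Stolyarov, Dimension estimates for vectorial measures with restricted spectrum, arXiv:2010.14961.

\bibitem{StTrace}
D.~Stolyarov, Trace inequalities for Sobolev martingales, arXiv:2211.13456.

\bibitem{VS}
J.~Van Schaftingen, Limiting Sobolev inequalities for vector fields and canceling linear differential operators,
J. Eur. Math. Soc. 15 (2013), 877--921.

\end{thebibliography}
\end{document}
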